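\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\title{Polynomial upper bound on nodal sets of parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider parabolic equations whose coefficients depend on space and time, the leading ones being Lipschitz for the parabolic distance. We show that, at each fixed time, the measure of the nodal set of a solution is bounded by a power of its doubling index. In this generality only a non-explicit bound, due to Huang and Jiang, was known. As an application we obtain polynomial nodal bounds for heat flows and for sums of Laplace eigenfunctions on smooth closed manifolds.
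\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $Q_r=B_r\times(-r^2,0]\subset\R^n\times\R$. Our subject is the zero set of a real weak solution of
\begin{equation}\label{eq:main}
\partial_tu=\dv(A\nabla u)+b\cdot\nabla u+Vu\quad\text{in }Q_2.
\end{equation}
All coefficients depend on $(x,t)$, and for some $\Lambda\ge1$ they satisfy the following conditions.
\begin{enumerate}
\item The matrix $A$ is symmetric and $\Lambda^{-1}I\le A\le\Lambda I$.
\item The lower order coefficients are measurable and $|b|+|V|\le\Lambda$.
\item $|A(x,t)-A(y,s)|\le\Lambda(|x-y|+|t-s|^{1/2})$.
\end{enumerate}

\subsection{Growth and nodal sets on a time slice}

Suppose that $u(\cdot,0)\not\equiv0$ in $B_1$. The \textit{nodal set} and the \textit{doubling index} of $u$ at time $0$ are
\[
Z=\{x:u(x,0)=0\},\qquad N_u=\log\left(3+\frac{\int_{Q_2}u^2\,dx\,dt}{\int_{B_1}u(x,0)^2\,dx}\right).
\]

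For elliptic equations, the measure of the nodal set is at most a power of the doubling index. This was proved by Logunov \cite{Lo} and extended by Georgiev and Roy-Fortin \cite{GR} to general operators with Lipschitz leading coefficients. The problem of estimating $\cH^{n-1}(Z)$ for parabolic equations goes back to Lin \cite{Li}. Table \ref{tab} lists the known results.

\begin{table}[h]
\centering
\caption{Known results for parabolic nodal sets}\label{tab}
\begin{tabular}{c|c|c}
Setting & Set & Result\\ \hline
$n=1$ & time slice & discreteness \cite{An}\\
analytic, time-independent & time slice & sharp bound \cite{Li}\\
analytic or Gevrey & time slice & explicit bounds \cite{K,CKL}\\
non-analytic & space-time & bounds from doubling \cite{HL,HKM}\\
conditions (1)--(3) & time slice & non-explicit bound $C(N_u)$ \cite{HJ}
\end{tabular}
\end{table}

Under (1)--(3), even the finiteness of $\cH^{n-1}(Z\cap B_1)$ is recent. It is due to Huang and Jiang \cite{HJ}, whose proof uses compactness and gives no rate. We show that the dependence on $N_u$ is polynomial.

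\begin{theorem}\label{thm:main}
There are $\alpha=\alpha(n)$ and $C=C(n,\Lambda)$ such that, under conditions (1)--(3), every solution of \eqref{eq:main} with $u(\cdot,0)\not\equiv0$ in $B_1$ satisfies
\[
\cH^{n-1}(Z\cap B_1)\le CN_u^{\alpha}.
\]
\end{theorem}

We start from the idea of \cite{Lo,GR}: frequency accumulates, so it can be nearly maximal only on few small cubes, and this gives a recursion for the nodal measure. In those papers a simplex lemma confines the bad cubes to a hyperplane, and a hyperplane lemma shows that they cannot fill it. The second statement is false on a time slice. Indeed, the caloric polynomial with $u(x,0)=x_n^k$ has maximal frequency at every point of $\{x_n=0\}$ and at every scale.

Two estimates take its place. First, if the frequency is almost constant along a hyperplane, then it is small off the hyperplane, with a power rate (Lemma \ref{lem:hyperplane}). Second, a hypersurface of almost maximal frequency can bend only at the price of a relative drop of the frequency (Proposition \ref{prop:stop}). The constants in both are independent of the size of the frequency. Section \ref{sec:tools} constructs a suitable frequency function, Section \ref{sec:acc} studies its accumulation, and Section \ref{sec:count} derives the recursion.

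We borrow several other ideas. The frequency is modelled on that of Poon \cite{P}. The use of integer pinching and cone splitting in Lemmas \ref{lem:rigid} and \ref{lem:flat} follows Naber and Valtorta \cite{NV} and \cite{HJ}. The stopping time graph and the square function in Section \ref{sec:count} come from the work of Jones \cite{J} and of David and Semmes \cite{DS}.

\subsection{Application: heat flows and sums of eigenfunctions}

Let $M$ be a closed connected $n$-manifold with a smooth family of metrics $g_t$, $0\le t\le1$. Given a bounded vector field $b$ and a bounded function $V$ on $M\times[0,1]$, consider
\begin{equation}\label{eq:flow}
\partial_tu=\Delta_{g_t}u+b\cdot\nabla u+Vu,\qquad u(\cdot,0)=u_0\in H^1(M)\setminus\{0\}.
\end{equation}

\begin{theorem}\label{thm:flow}
If $\lambda\ge1$ and $\|\nabla u_0\|_2^2\le\lambda\|u_0\|_2^2$, then
\[
\cH^{n-1}(\{u(\cdot,1)=0\})\le C\lambda^{\alpha},
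\]
where $\alpha=\alpha(n)$ and $C$ depends only on $(M,g_t)$, $\|b\|_\infty$ and $\|V\|_\infty$. For a fixed smooth metric, the same bound holds for the nodal set of every nonzero linear combination of Laplace eigenfunctions with eigenvalues at most $\lambda$.
\end{theorem}

For sums of eigenfunctions, Jerison and Lebeau \cite{JL} obtained the sharp bound when the metric is analytic. For smooth metrics the measure was known to be finite, see \cite{BBH}.

\begin{remark}
We do not determine the best exponent in Theorem \ref{thm:main}. It cannot be $1$ in general. The preprint \cite{O} gives eigenfunctions $\phi_\lambda$ of a smooth metric in dimension five whose nodal measure exceeds $\lambda^{1/2+\epsilon_0}$, while the stationary solutions $e^{\sqrt\lambda x_6}\phi_\lambda$ have doubling index $O(\sqrt\lambda)$ by \cite{DF}.
\end{remark}

\begin{remark}
The constants $c,C$ may change from line to line. They depend only on $n$, except in Subsection \ref{sub:red} and in the proofs of Lemma \ref{lem:freeze} and Proposition \ref{prop:freq}, where they may depend on $\Lambda$, and in Section \ref{sec:app}. A dyadic number is an integer power of $2$.
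\end{remark}

\section{Parabolic tool box}\label{sec:tools}

\subsection{Reduction to a small ball}\label{sub:red}

We use one result on unique continuation, the two-sphere one-cylinder inequality of Escauriaza, Fern\'andez and Vessella \cite[Theorem 2]{EFV}. If $u$ solves \eqref{eq:main} in $Q_4$ under (1)--(3) and $0<r\le1/2$, then
\begin{equation}\label{eq:EFV}
\int_{B_1}u(x,0)^2\le\Big(\int_{B_r}u(x,0)^2\Big)^{\vartheta}\Big(C\int_{Q_4}u^2\Big)^{1-\vartheta},\qquad\vartheta=\frac1{1+C\log(1/r)}.
\end{equation}

Normalize $\int_{Q_2}u^2=1$. Rescaled copies of \eqref{eq:EFV}, applied along chains of balls of bounded length, give $\int_{B(x,r)}u(\cdot,0)^2\ge r^{CN_u}$ for $x\in B_{3/2}$ and $r\le1/20$. Solutions are locally bounded. After an affine change of variables around a given point of $\overline B_1$, and after enlarging $\Lambda$, we may therefore assume that $u$ is a solution in $Q_1$ with
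\begin{equation}\label{eq:norm}
|u|\le1,\quad A(0,0)=I,\quad\int_{B(x,r)}u(\cdot,0)^2\ge r^{N_0}\quad(|x|,r\le1/4),
\end{equation}
where $N_0=CN_u$. With a sufficiently small $c_\Lambda=c(n,\Lambda)$, put
\[
\tau_0=c_\Lambda N_0^{-3000},\qquad\Omega=B(0,\sqrt{\tau_0}),\qquad N_*=\tau_0^{-1/500}.
\]
Since $B_1$ is covered by polynomially many balls of radius comparable to $\sqrt{\tau_0}$, Theorem \ref{thm:main} follows once we find dimensional constants $K,C,\alpha$ such that
\begin{equation}\label{eq:goal}
\cH^{n-1}\big(Z\cap B(0,\sqrt{\tau_0}/K)\big)\le CN_*^\alpha.
\end{equation}

\subsection{Caloric functions}

Let $v\not\equiv0$ be a solution of $\partial_tv=\Delta v$ of polynomial growth in a strip ending at $t=0$. Let $d\mathfrak g$ be the standard Gaussian measure on $\R^n$. We always write $\sigma=\log\tau$, and we set
\[
H_v(x,\tau)=\int v(x+\sqrt{2\tau}\,y,-\tau)^2d\mathfrak g(y),\quad F_v=\log H_v,\quad\beta_v=\partial_\sigma F_v,\quad W_v=\partial_\sigma^2F_v.
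\]
The function $y\mapsto v(x+\sqrt{2\tau}y,-\tau)$ evolves by $\partial_\sigma=\frac12\cL$, where $\cL=-\Delta+y\cdot\nabla$. If $\psi$ is its normalization in $L^2(d\mathfrak g)$, then
\begin{equation}\label{eq:psi}
\beta_v=\|\nabla\psi\|^2,\qquad W_v=\|(\cL-\beta_v)\psi\|^2,\qquad\partial_\sigma\psi=\tfrac12(\cL-\beta_v)\psi.
\end{equation}
The eigenvalues of $\cL$ are $0,1,2,\dots$, and its eigenfunctions correspond to caloric polynomials homogeneous about $(x,0)$. Thus $\beta_v$ and $W_v$ are the mean and variance of an integer random variable, and
\begin{equation}\label{eq:integer}
W_v\ge\tfrac12\dist(\beta_v,\Z),\qquad\|\psi-\psi_k\|\le C\sqrt{W_v},
\end{equation}
where $\psi_k$ is a unit eigenfunction whose eigenvalue $k$ is nearest to $\beta_v$. For a caloric polynomial $P$, the Hermite expansion gives
\begin{equation}\label{eq:fock}
H_P(x,\tau)=\sum_{j\in\mathbb N_0^n}\frac{(2\tau)^{|j|}}{j!}\,(\partial_x^jP(x,0))^2.
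\end{equation}

Differentiating the heat kernel shows that $m=\sqrt{2\tau}\nabla F_v$ and $\Sigma=I+2\tau\nabla^2F_v$ are the mean and the covariance of $\psi^2d\mathfrak g$. In particular $\Sigma\ge0$, which is Hamilton's inequality \cite{Ha}. Since $m=2\langle\psi,\nabla\psi\rangle$, we have $|m|^2\le4\beta_v$, that is, $|\nabla F_v|^2\le2\partial_\tau F_v$. Integration along a segment yields
\begin{equation}\label{eq:harnack}
F_v(x',\tau')\le F_v(x,\tau)+\frac{|x-x'|^2}{2(\tau-\tau')},\qquad\tau'<\tau.
\end{equation}
For $q\in\R^n$ the function $\tilde v(y,t)=e^{q\cdot y/2+|q|^2t/4}v(x+y+tq,t)$ is also caloric. Hence
\begin{equation}\label{eq:boost}
F_v(x+\tau q,\tau)+\tau|q|^2/2=F_{\tilde v}(0,\tau)\quad\text{is convex in }\sigma.
\end{equation}

We also need a partial converse of $|m|^2\le4\beta_v$. It is a form of the uncertainty principle.

\begin{lemma}\label{lem:unc}
With $T_v=1+\tr\Sigma$, we have $\beta_v-|m|^2/4\le C\big(W_vT_v+\sqrt{\beta_vT_v}\big)$.
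\end{lemma}

\begin{proof}
Let $k^2=\beta_v-|m|^2/4$ and $\ell=a\sqrt{T_v}$, where $a$ is a large dimensional constant. We may assume $k^2>a\ell\sqrt{\beta_v}$, so that $\sqrt{\beta_v}\ge k\ge a\ell$. The function $\varphi=(2\pi)^{-n/4}e^{-|y|^2/4}\psi$ has unit norm in $L^2(dy)$, and
\[
\|(\Delta+U)\varphi\|^2=W_v,\qquad U=\beta_v+n/2-|y|^2/4.
\]
On $B(m,4\ell)$ we have $|U-k^2|+|(y-m)\cdot\nabla U|\le Ck^2/a$.

By Chebyshev's inequality, the norm of $\varphi$ outside $B(m,\ell)$ is at most $1/a$. By Caccioppoli's inequality, the norm of $\nabla\varphi$ on $\{2\ell\le|y-m|\le3\ell\}$ is then at most $C(k/a+\sqrt{W_v})$. Cutting $\varphi$ off in this annulus gives a function $\varphi_1$ supported in $B(m,3\ell)$ with $\|\varphi_1\|\ge1/2$, for which $g=-(\Delta+U)\varphi_1$ satisfies $\|g\|\le C(\sqrt{W_v}+k/(a\ell))$. The Rellich identity
\[
\int g\,\big(2(y-m)\cdot\nabla\varphi_1+(n-1)\varphi_1\big)=\int|\nabla\varphi_1|^2+\big(U+(y-m)\cdot\nabla U\big)\varphi_1^2
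\]
implies $k\le C\ell\|g\|\le C\ell\sqrt{W_v}+Ck/a$. For large $a$ this gives $k^2\le CW_vT_v$.
\end{proof}

\subsection{Freezing the coefficients}

Assume \eqref{eq:norm}. Let $w=\chi u$, where $\chi\in C_c^\infty(B_1)$, $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Let $\Gamma_x$ be the heat kernel of the constant coefficient operator $\dv(A(x,0)\nabla)$, and put
\[
H(x,\tau)=\int w(y,-\tau)^2\,\Gamma_x(y-x,\tau)\,dy\le1.
\]
The \textit{model at} $(x,\tau)$ is the bounded solution $v$ of $\partial_tv=\dv(A(x,0)\nabla v)$ with $v(\cdot,-\tau)=w(\cdot,-\tau)$. We define $H_v$ using the kernel $\Gamma_x$ at all centres. The previous subsection applies to $v$ after a linear change of variables, which is $I+O(\sqrt{\tau_0})$ when $x\in\Omega$.

\begin{lemma}\label{lem:freeze}
Let $|x|\le1/8$, $\tau\le10\tau_0$ and $L=\tau^{-1/1000}$, and let $v$ be the model at $(x,\tau)$. If $|x'-x|\le2\sqrt\tau$ and $\tau^2\le\tau'\le\tau$, then
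\[
H(x',\tau)\ge e^{-L},\qquad|H(x',\tau')-H_v(x',\tau')|\le\tau^{1/3}H(x',\tau).
\]
\end{lemma}

\begin{proof}
Apply the energy inequality on $(-\tau,0)$ with the weight $e^{-|y-x'|/\sqrt\tau}$, and split the integral at time $-\tau$ at the radius $c\sqrt{L\tau}$. Together with \eqref{eq:norm} this gives
\[
\tau^{N_0/2}\le Ce^{L/2}H(x',\tau)+Ce^{-c\sqrt L}.
\]
By the choice of $\tau_0$, the number $N_0\log(1/\tau)$ is much smaller than $\sqrt L$. The first assertion follows.

For the second, change variables so that $A(x,0)=I$. Write $s=-t\in[\tau^2,\tau]$, and take norms in $L^2(\Gamma_x(y-x',s)dy)$. Outside $B(x',L\sqrt s)$, the kernels and their gradients are at most $\tau^{-C}e^{-cL^2}$. The functions $w,v$ are bounded, and their gradients are bounded in space-time $L^2$. This region therefore contributes much less than $\tau e^{-L}$ to every integral below, and we omit these terms.

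We have $\partial_tw=\Delta w+\dv Y+g$, where $|Y|\le CL\sqrt\tau|\nabla w|$ and $|g|\le C(|w|+|\nabla w|)$ in $B(x',L\sqrt s)$. Both $z=w$ and $z=w-v$ thus satisfy
\[
\frac d{dt}\|z\|^2+\|\nabla z\|^2\le\|Y\|^2+C\big(Ls^{-1/2}\|Y\|+\|g\|\big)\|z\|.
\]
For $z=w$ the right side is at most $\frac12\|\nabla w\|^2+C(1+L^4\tau/s)\|w\|^2$. Gronwall's lemma gives $\sup\|w\|^2+\int\|\nabla w\|^2ds\le CH(x',\tau)$. For $z=w-v$ we then obtain
\[
\sup\|w-v\|^2\le CL^4\tau\log(1/\tau)H(x',\tau).
\]
Finally, $\Gamma_{x'}/\Gamma_x=1+O(L^2\sqrt\tau)$ on the region that we retained.
\end{proof}

\subsection{The frequency function}

A mollification of $\log H$ inherits the differential inequalities of the models.

\begin{proposition}\label{prop:freq}
There is a smooth function $F$ on $\Omega\times(0,\tau_0]$ with $|F-\log H|\le2\tau^{1/20}$ such that $\beta=\partial_\sigma F$, $W=\partial_\sigma^2F$ and $T=2n+1+2\tau\Delta F$ have the following properties, with constants independent of $\Lambda$.
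\begin{enumerate}[label=(\alph*)]
\item $0\le\beta\le N_*$ and $W\ge c\dist(\beta,\Z)+c\tau^{1/20}$. If $x\in Z$, then $\beta(x,\cdot)\ge1$.
\item $\nabla^2F\ge-I/\tau$ and $-1\le\beta-\frac\tau2|\nabla F|^2\le C\big(WT+\sqrt{(\beta+1)T}\big)$.
\item $F(x+\tau q,\tau)+(1+1/N_*)\tau|q|^2/2$ is convex in $\sigma$ for every $q\in\R^n$.
\item Suppose that $N\ge1$ and $\beta(\cdot,\tau)\le N$ on $B(x,\sqrt\tau)\subset\Omega$. Put $\Phi_{x,\tau}(\xi)=F(x+\sqrt\tau\xi,\tau)-F(x,\tau)$. For $a>0$ and $|\xi|\le\min(1/2,a/\sqrt N)$,
\[
|\partial_\sigma\Phi_{x,\tau}(\xi)|+|\Phi_{x,\tau}(\xi)-\Phi_{x,\tau}(-\xi)|\le C_a\sqrt{W(x,\tau)}.
\]
If $\beta(x,\tau)\ge3/4$, there is a unit vector $\omega$ such that, for all these $\xi$,
\[
\Phi_{x,\tau}(\xi)\ge c(\omega\cdot\xi)^2-C_a\sqrt{W(x,\tau)}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1 - A rough frequency bound.}
Regard $F_0=\log H$ as a function of $(x,\sigma)$. Fix $\sigma_0\le\log(2\tau_0)$ and put $\tau=e^{\sigma_0}$, $L=\tau^{-1/1000}$, $h=L^{-2}$ and
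\[
d_k=F_0(x,\sigma_0+kh)-F_0(x,\sigma_0+(k-1)h).
\]
Since $-L\le F_0\le0$ on $[\sigma_0,\sigma_0+1]$, some $d_k$ with $1\le k\le1/h$ is at most $2Lh$. Whenever $d_k\le1$, Lemma \ref{lem:freeze} and the monotonicity and convexity of $F_v$, for the model at $\sigma_0+kh$, give $d_{k-1}\le d_k+C\tau^{1/3}$. Hence $d_0\le3Lh$ for every $|x|\le1/8$.

Now let $v$ be the model at $(x,e^{\sigma_0})$ with $x\in\Omega$. On the set where $|x'-x|\le2\sqrt\tau$ and $\sigma_0-3h\le\sigma\le\sigma_0-h$, we conclude that
\[
\beta_v\le4L,\qquad H_v(x',e^\sigma)\ge cH_v(x',e^{\sigma_0}),\qquad|F_0-F_v|\le C\tau^{1/3}.
\]
As $k^je^{-kh}\le C_jh^{-j}$ for all $k\ge0$, the Hermite expansion shows that the derivatives of $F_v$ of orders one to three, in the variables $(x'/\sqrt\tau,\sigma)$, are at most $CL^6$ on this set.

\textbf{Step 2 - Mollification.}
For a standard mollifier $\varphi$ on $\R^{n+1}$ define
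\[
F(x,\tau)=\tau^{1/20}+\int F_0(x+\tau^{3/5}\xi,\sigma+\tau^{1/10}s)\,\varphi(\xi,s)\,d\xi\,ds.
\]
Given $(x,\tau)$, use Step 1 with $\sigma_0-2h=\sigma$. In the rescaled variables, $F-\tau^{1/20}-F_v$ and its derivatives up to order two are bounded on $B(x,\sqrt\tau)\times\{\tau\}$ by
\[
C\tau^{1/3-1/5}+CL^6\tau^{1/10}\le\tau^{1/12}.
\]
In particular $W\ge W_v+\tau^{1/20}/500$ and $0\le\beta-\beta_v\le\tau^{1/20}$. The inequalities in (a) now follow from \eqref{eq:integer}, from $\beta_v\le4L$ at $\tau=\tau_0$, and from the monotonicity of $\beta$. Property (b) follows from $\Sigma\ge0$, $|m|^2\le4\beta_v$ and Lemma \ref{lem:unc}; the linear change of variables costs only $C\sqrt{\tau_0}N_*$. For (c) we use \eqref{eq:boost}. The error in the second derivative is at most $C\tau^{1/12}+C\tau_0^{1/12}\tau|q|^2$, and it is absorbed by the terms $\tau^{1/20}$ and $\tau|q|^2/(2N_*)$.

If $x\in Z$, the H\"older continuity of $u$ makes $H(x,\tau)$ decay like a positive power of $\tau$. So the limit of $\beta(x,\tau)$ as $\tau\to0$ is positive. By the lower bound on $W$ it is an integer. This completes (a).

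\textbf{Step 3 - Proof of (d).}
Since $\tau^{1/12}\le C\sqrt W$, it suffices to treat a caloric function. In that case
\[
e^{\Phi(\xi)}=\int\psi^2e^{\xi\cdot y/\sqrt2-|\xi|^2/4}\,d\mathfrak g,
\]
and $|\Phi(\pm\xi)|+|\Phi(\pm2\xi)|\le C_a$ by the gradient bound in (b). The estimate for $\partial_\sigma\Phi$ follows from \eqref{eq:psi} and the Cauchy--Schwarz inequality. If $\psi$ is replaced by $\psi_k$, the integral becomes
\[
\|\psi_k(\cdot+\xi/\sqrt2)\|^2=\sum_{j\ge0}\frac{\|(\xi\cdot\nabla)^j\psi_k\|^2}{2^j(j!)^2}.
\]
This is even in $\xi$ and lies between $1+\frac12\|\xi\cdot\nabla\psi_k\|^2$ and $e^{\sqrt{2k}|\xi|}$. By \eqref{eq:integer} and Cauchy--Schwarz, it differs from $e^{\Phi(\xi)}$ by at most $C_a\sqrt{W_v}$. It remains to note that the quadratic form $\|\xi\cdot\nabla\psi_k\|^2$ has trace $k$, and that $k\ge1$ if $\beta\ge3/4$.
\end{proof}

If $\beta(x,\cdot)$ increases from $\beta_-$ to $\beta_+$ on an interval of $\sigma$, then (a) gives, on that interval,
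\begin{equation}\label{eq:sqrtW}
\int\sqrt W\,d\sigma\le C\int_{\beta_-}^{\beta_+}\frac{d\beta}{\sqrt{\dist(\beta,\Z)}}\le C\big(\beta_+-\beta_-+\sqrt{\beta_+-\beta_-}\big).
\end{equation}

\section{Accumulation of frequency}\label{sec:acc}

At frequency $N\in[1,N_*]$, the length naturally attached to the time $\tau$ is $r=\sqrt{2N\tau}$. We therefore put
\[
G(x,r)=\frac1{2N}F\Big(x,\frac{r^2}{2N}\Big),\qquad D=r\partial_r,\qquad\nu=DG=\frac\beta N.
\]
In Lemmas \ref{lem:open}, \ref{lem:simplex} and \ref{lem:hyperplane} we assume that $\nu$ is defined and at most $2$ at all points and radii that occur. Proposition \ref{prop:freq} gives
\begin{gather}
D\nu\ge0,\qquad\nabla^2G\ge-I/r^2,\qquad T=2n+1+2r^2\Delta G\ge1,\label{eq:convex}\\
-1/N\le\nu-r^2|\nabla G|^2\le C\big(T\,D\nu+\sqrt{T/N}\big),\label{eq:eikonal}\\
G(x+r^2q,r)+(1+1/N)r^2|q|^2/2\ \text{ is convex in }\log r.\label{eq:galileo}
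\end{gather}
Comparing $\nu$ with the increment of $G$ between $r$ and $3r$, we also get
\begin{equation}\label{eq:near}
r|\nabla G|\le2,\qquad\nu(x,r)\le\nu(y,3r)+4|x-y|/r.
\end{equation}
These relations are invariant under rigid motions and dilations, so we state the lemmas at the origin and at scale $1$.

\subsection{Growth away from a point of stable frequency}

The first lemma says that where the frequency is nearly constant, $G$ grows at nearly the largest rate allowed by \eqref{eq:eikonal}. Put $K_0=e^{12}$.

\begin{lemma}\label{lem:open}
There are dimensional constants $M_0\ge2$ and $c_0>0$ with the following property. Let $0<\lambda\le1/2$, let $\omega$ be a unit vector, and put $d=\nu(0,K_0)-\nu(0,1/K_0)+1/N$. Suppose that
\[
d\le c_0\lambda^{M_0}z,\qquad z\le c_0\lambda,\qquad|\nu(0,1)-1|\le c_0\lambda,
\]
and that the component of $\nabla G$ orthogonal to $\omega$ has length at most $c_0\lambda$ on $B_{2z}\times[1/3,3]$. Then
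\[
G(z\omega,1)-G(0,1)\ge(1-\lambda)z.
\]
\end{lemma}

\begin{proof}
The function $g(y,s)=G(y,e^s)-G(0,1)-\nu(0,1)s$ is convex in $s$, and $|g(y,s)|\le2e^{-s}|y|+Cd$ for $|s|\le12$. Convexity at $s,s+5,s+10$ improves the lower bound to
\begin{equation}\label{eq:lower}
g(y,s)\ge-\tfrac1{10}e^{-s}|y|-Cd,\qquad|s|\le1.
\end{equation}
Write $y=y'+h\omega$ with $y'\perp\omega$, and set $\phi(y,s)=e^{-s}h-g(y,s)$.

\begin{claim}
Let $\lambda\le\kappa\le2$, $\bar\zeta=2^{M_0}\zeta\le z$ and $d\le4^{M_0}c_0\kappa\zeta$. If $\phi(\zeta\omega,0)\le\kappa\zeta$, then $\phi(\bar\zeta\omega,0)\le\kappa\bar\zeta/2$.
\end{claim}

Let $k$ be the least integer with $2^{1-k}\le\lambda$. The hypotheses of the claim hold for $\kappa=2$ and $\zeta=2^{-M_0k}z\ge(\lambda/4)^{M_0}z$, by \eqref{eq:lower}. Applying the claim $k$ times proves the lemma.

Suppose that the claim fails. We take $M_0$ large and even. Below, $C$ is independent of $M_0$, and $o(\cdot)$ refers to $c_0\to0$ with $M_0$ fixed. Thus $d=o(\kappa\zeta)$ and $\bar\zeta=o(\kappa)$. We work with $|y'|\le\zeta$ and $\zeta\le h\le\bar\zeta$.

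\textbf{Step 1 - Dependence on $s$.}
For $|s|\le1$, \eqref{eq:near} and \eqref{eq:eikonal} give $\nu=1+o(\kappa)$ and $e^s|\nabla g|\le1+o(\kappa)$ on $B_{2z}$. Also $g(y',s)=o(\kappa\zeta)$. Hence $\phi\ge-\kappa h$. The function $g(h\omega,0)+h^2/2$ is convex and vanishes at $h=0$, so the hypothesis at $h=\zeta$ implies $\phi(y,0)\le2\kappa h$. Moreover $\phi_{ss}\le3h$. Applying these three bounds to the concave function $\phi-\frac32hs^2$ on $|s|\le\sqrt{\kappa/2}$, we find
\begin{equation}\label{eq:phi}
|\phi|\le C\kappa h,\qquad|\phi_s|\le C\sqrt\kappa\,h\qquad(|s|\le\sqrt\kappa/3).
\end{equation}
Since the claim fails, it follows that $\phi(y'+\bar\zeta\omega,s)\ge\kappa\bar\zeta/4$ for $s\in J=[-c\sqrt\kappa,c\sqrt\kappa]$. It also follows that the mean of $D\nu=e^{-s}h-\phi_{ss}$ over $J$ is at most $Ch$.

\textbf{Step 2 - The normal slope.}
Put $a=e^s\partial_hg$, so that $1-a=e^s\partial_h\phi$. Since $\phi_{hh}\le9$,
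\[
\frac{\phi(y'+\bar\zeta\omega,s)-\phi(y,s)}{\bar\zeta-h}-o(\kappa)\le\partial_h\phi(y,s)\le\frac{\phi(y,s)-\phi(y',s)}h+o(\kappa).
\]
For $s\in J$ and $h\le2^{M_0/2}\zeta$, we deduce from \eqref{eq:lower} and \eqref{eq:phi} that
\begin{equation}\label{eq:a}
\kappa/10\le1-a\le\min(C\kappa,3/2).
\end{equation}
Therefore $\nu-e^{2s}|\nabla g|^2\ge\kappa/30$ there, and \eqref{eq:eikonal} gives
\begin{equation}\label{eq:contr}
\sqrt\kappa\le C\sqrt{T\,D\nu}+C(T/N)^{1/4}.
\end{equation}

\textbf{Step 3 - Averaging.}
Let $\bar a(h)$ be the mean of $a$ over $|y'|\le\zeta$, $s\in J$. By \eqref{eq:a}, there is $h_0=2^i\zeta$ with $0\le i<M_0/2$ such that $\bar a(2h_0)-\bar a(h_0)\le C\kappa/M_0$. We average over $|y'|\le\zeta$, $h_0\le h\le2h_0$, $s\in J$. By the divergence theorem, the mean of $e^s\Delta_{y'}g$ is $o(\kappa/h_0)$. As $0\le T\le3e^{-s}T$, the mean of $T$ is at most $C\kappa/(M_0h_0)$. The mean of $D\nu$ is at most $Ch_0$, and $1/N\le d=o(\kappa h_0)$. H\"older's inequality now turns \eqref{eq:contr} into
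\[
\sqrt\kappa\le C\sqrt{\kappa/M_0}+o(\sqrt\kappa),
\]
which is a contradiction.
\end{proof}

\subsection{A simplex lemma}

\begin{definition}
A point $x$ is $\epsilon$-pinched at scale $r$ if $|\nu(x,r')-1|\le\epsilon$ for $\epsilon r\le r'\le r/\epsilon$.
\end{definition}

The following is the parabolic counterpart of the simplex lemma of \cite{Lo,GR}. The lower bound on $\nabla^2G$ replaces their covering by balls.

\begin{lemma}\label{lem:simplex}
Let $\epsilon$ be small, and let $X\subset\overline B_1$ be a set of points that are $\epsilon$-pinched at scale $1$, with $0\in X$. Then
\begin{equation}\label{eq:equal}
|G(x,r)-G(0,1)-\log r|\le\sqrt\epsilon\qquad(x\in X,\ \epsilon\le r\le1/(3\epsilon)).
\end{equation}
If $N\ge1/\epsilon$, then $X$ lies within $C\epsilon^{1/4}$ of a hyperplane.
\end{lemma}

\begin{proof}
Put $g(y,r)=G(y,r)-G(0,1)-\log r$. For $|y|\le1$, \eqref{eq:near} gives $|g(y,1/(3\epsilon))|\le C\epsilon\log(1/\epsilon)$, and $\nu(y,r)\le1+C\epsilon$ for $r\le1/(3\epsilon)$. Integrating downwards in $\log r$, we obtain \eqref{eq:equal}, and also $g\ge-\sqrt\epsilon$ on all of $\overline B_1$ for the same radii.

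Let $r_1=\epsilon^{-1/4}$. For $r$ comparable to $r_1$, \eqref{eq:convex} gives $g\le C\sqrt\epsilon$ on the convex hull of $X$. On the hull we thus have $|g|\le C\sqrt\epsilon$, and then $|\nu-1|\le C\sqrt\epsilon$ by convexity in $\log r$. Suppose that the hull contains a ball $B(y,3z)$ with $z=C_1\epsilon^{1/4}$. By \eqref{eq:convex}, $r_1|\nabla G|\le C/C_1$ on $B(y,2z)$. If $C_1$ is large, Lemma \ref{lem:open} applies at $y$ and at scale $r_1$, with $\lambda=1/2$ and any $\omega$. It gives
\[
g(y+z\omega,r_1)-g(y,r_1)\ge\frac z{2r_1}=\frac{C_1}2\sqrt\epsilon,
\]
which is impossible. Since the width of a convex set is at most $C$ times its inradius, the proof is complete.
\end{proof}

\subsection{Two hyperplane lemmas}

A hyperplane can be filled with pinched points. When it is, the frequency away from it is small.

\begin{lemma}\label{lem:hyperplane}
Let $\gamma=1/(10M_0)$, let $\epsilon$ be small, $N\ge1/\epsilon$ and $|\omega|=1$. Suppose that every point of $\omega^\perp\cap B_{1/2}$ is within $\epsilon$ of a point that is $\epsilon$-pinched at scale $1$. Then $\nu(\omega,\epsilon^\gamma)\le C\epsilon^\gamma$.
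\end{lemma}

\begin{proof}
Let $g$ be as in the last proof, $z=\epsilon^{1/4}$ and $\lambda=\epsilon^\gamma$. For $r$ comparable to $1$, \eqref{eq:equal} and \eqref{eq:near} give $|g|\le C\sqrt\epsilon$ on $\omega^\perp\cap B_{1/2}$. Hence $|\nu(0,r)-1|\le C\sqrt\epsilon$, and $|g|\le Cz$ within distance $2z$ of this disc. Using \eqref{eq:convex} on segments of length $\sqrt z$, we see that the component of $\nabla G$ orthogonal to $\omega$ is at most $C\sqrt z$ on $B_{2z}$. So Lemma \ref{lem:open} applies at the scale $r_1=\sqrt{1-z}$, and gives $g(z\omega,r_1)\ge(1-\lambda)z-C\sqrt\epsilon$.

By \eqref{eq:galileo}, the function
\[
\Psi(r)=G((1-r^2)\omega,r)+(1+1/N)r^2/2
\]
is convex in $\log r$. We have
\[
\Psi(1)-\Psi(r_1)=-\log r_1-g(z\omega,r_1)+(1+1/N)z/2\le\lambda z+Cz^2\le2\lambda z.
\]
As $-\log r_1\ge z/2$, it follows that $D\Psi\le4\lambda$ on $(0,r_1]$. Finally $|\Psi(r)-G(\omega,r)|\le3r$ by \eqref{eq:near}, and so $\nu(\omega,\lambda)\le G(\omega,3\lambda)-G(\omega,\lambda)\le C\lambda$.
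\end{proof}

If the pinching is extremely strong, there are no zeros at all away from the hyperplane. Here we can afford very poor constants.

\begin{lemma}\label{lem:rigid}
For $0<a<1$ there is $C_a=C(n,a)$ with the following property. Let $N\ge1$ and $\beta(\cdot,\tau)\le N$ on $B'=B(x_1,\sqrt\tau)\subset\Omega$. Suppose that $x_1,\dots,x_n\in B'$ span a simplex of $(n-1)$-volume at least $a\tau^{(n-1)/2}$, and that
\[
\beta(x_i,\tau)-\beta(x_i,e^{-3}\tau)\le\delta_N:=(2N)^{-C_aN},\qquad i=1,\dots,n.
\]
Then $Z\cap B'$ lies within $a\sqrt\tau$ of the hyperplane through these points.
\end{lemma}

\begin{proof}
We write $\cE$ for factors $(2N)^{CN}$, where $C$ depends on $n$ and $a$ but not on $C_a$. Proposition \ref{prop:freq}(a) forces $\tau^{1/20}\le C\delta_N$. Let $v$ be the model at $(x_1,\tau)$. For $x\in B'$ and $a^2\tau/(1000N^2)\le\tau'\le\tau$ we have $H(x,\tau)\le\cE H(x,\tau')$. By Lemma \ref{lem:freeze}, $|F-F_v|\le C\delta_N$ at these points. We now rescale so that $x_1=0$, $\tau=1$ and $H_v(0,1)=1$. By the gradient bound for $F$, we have $\cE^{-1}\le H_v\le\cE$ at the same points.

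The convexity of $F_v$ gives $\beta_v(x_i,e^{-1})-\beta_v(x_i,e^{-2})\le C\delta_N$. So $W_v(x_i,\tau_i)\le C\delta_N$ for some $\tau_i\in[e^{-2},e^{-1}]$. By \eqref{eq:integer} and \eqref{eq:harnack}, there is a polynomial solution $P_i$ of the frozen equation, homogeneous about $(x_i,0)$ of degree $k_i\le2N$, such that
\[
H_{v-P_i}\le\cE\delta_N\quad\text{on }B'\times(0,e^{-3}].
\]
Write $P_i(x,0)=h_i(x-x_i)$. By \eqref{eq:fock}, each $h_i$ has a coefficient of size at least $\cE^{-1}$, while all coefficients of $h_i(x-x_i)-h_1(x)$ are at most $\cE\sqrt{\delta_N}$. Hence the $k_i$ have a common value $k$. The terms of degrees $k$ and $k-1$ show that the coefficients of $x_i\cdot\nabla h_1$ are at most $\cE\sqrt{\delta_N}$. Up to such an error, $h_1$ therefore equals $c_*(\omega\cdot x)^k$, where $\omega$ is the unit normal of the hyperplane and $|c_*|\ge\cE^{-1}$.

Let $P$ be the polynomial solution with this trace. Then $H_{v-P}\le\cE\delta_N$ on $B'\times(0,e^{-3}]$. If $|\omega\cdot x|\ge a$, then \eqref{eq:fock} gives
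\[
1\le\frac{H_P(x,\tau')}{c_*^2(\omega\cdot x)^{2k}}\le e^{3k^2\tau'/a^2}.
\]
For $\tau'=a^2/(100N^2)$ and large $C_a$, we conclude that $F(x,\tau')-F(x,\tau'/e)<1$. Thus $\beta(x,\tau'/e)<1$, and $x\notin Z$.
\end{proof}

\section{Counting cubes and the nodal estimate}\label{sec:count}

We choose dimensional constants in this order: a small $\eta$, a large $N_1$, and a small $\epsilon<1/N_1$. We put $K=\epsilon^{-2}$. The letter $\delta$ denotes any quantity that, for fixed $\eta$, can be made arbitrarily small by the choice of $N_1$ and then $\epsilon$. Before Subsection \ref{sub:rec}, the constants $C$ do not depend on $\eta$, $N_1$ or $\epsilon$.

\begin{definition}
For $1\le N\le N_*$, a closed ball $\overline B(x,r)$ is $N$-admissible if $B(x,Kr)\subset\Omega$ and $\beta(\cdot,(Kr)^2/(2N))\le N$ on $B(x,Kr)$.
\end{definition}

Let $\cH$ be the $(n-1)$-dimensional Hausdorff premeasure with an arbitrary fixed mesh. Define
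\[
\cF(N)=\sup\big\{r^{1-n}\cH(Z\cap\overline B(x,r)):\overline B(x,r)\text{ is $N$-admissible}\big\},
\]
and $\cF(N)=0$ for $N<1$. This function is nondecreasing, and it is bounded because the mesh is fixed. We shall prove $\cF(N)\le CN^\alpha$ uniformly in the mesh. Since $\overline B(0,\sqrt{\tau_0}/K)$ is $N_*$-admissible, this gives \eqref{eq:goal}.

Fix an $N$-admissible ball $B$ and rescale it to have diameter $1$. Then $\nu\le1$ on $KB$ for radii up to $K/2$. The sets
\[
E(r)=\{x\in B:\nu(x,\epsilon r)\ge1-\epsilon\},\qquad0<r\le10^3,
\]
increase with $r$, and the points of $E(r)$ are $\epsilon$-pinched at scale $r$. Until the end of the proof we assume $E(1)\ne\emptyset$.

\subsection{The graph of almost maximal frequency}

\begin{lemma}\label{lem:flat}
For $x\in E(r)$, the set $E(r)\cap\overline B(x,r)$ lies within $\delta r$ of a hyperplane through $x$. If $N<N_1$, all these hyperplanes can be taken parallel.
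\end{lemma}

\begin{proof}
For $N\ge N_1$, apply Lemma \ref{lem:simplex} with $1/N_1$ in place of $\epsilon$.

Let $N<N_1$, and let $o(1)$ refer to $\epsilon\to0$. Fix $x_0\in E(10^3)$ and $\tau_1\in[1/\epsilon,3/\epsilon]$ with $W(x_0,\tau_1)\le\epsilon N$. Let $\omega$ be the vector given by Proposition \ref{prop:freq}(d) at $(x_0,\tau_1)$. Take $y\in E(r)\cap\overline B(x,r)$ and put $\xi=(y-x)/(2r)$. By \eqref{eq:equal}, $\Phi_{x,4r^2}(\xi)=o(1)$. Between $4r^2$ and $\tau_1$ the frequency at $x$ increases by at most $\epsilon N$, so (d) and \eqref{eq:sqrtW} give $\Phi_{x,\tau_1}(\xi)=o(1)$. Since $|\nabla F(\cdot,\tau_1)|=o(1)$, also $\Phi_{x_0,\tau_1}(\xi)=o(1)$. Hence $\omega\cdot\xi=o(1)$.
\end{proof}

Choose coordinates in which one of the hyperplanes for $r=10^3$ is $\{x_n=0\}$, and let $\pi$ be the projection onto it. For dyadic $r\le1$, we call a point $x\in E(r)$
\begin{itemize}
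\item \textit{exposed} at scale $r$ if there is a unit vector $\xi\in\R^{n-1}$ such that $\xi\cdot\pi(y-x)\le\eta r$ for all $y\in E(r)\cap\overline B(x,r)$;
\item \textit{tilted} at scale $r$ if $|y_n-x_n|>\eta^2r$ for some $y\in E(r)\cap\overline B(x,r)$.
\end{itemize}
Let $S(r)$ consist of the points of $E(r)$ that are neither exposed nor tilted at any dyadic scale in $(r,1]$. These sets increase with $r$. Let $R$ be the set of points that are exposed or tilted at some scale. A point of $R$ belongs to $S(r)$ for the largest such scale $r$.

If $x,y\in S(r)$ and $|x-y|>r$, then $x$ is not tilted at the dyadic scale in $[|x-y|,2|x-y|)$. Therefore
\begin{equation}\label{eq:cone}
|x-y|\le\max(r,2|\pi x-\pi y|),\qquad x,y\in S(r).
\end{equation}

For $x\in S(r)$ there is an affine function $\ell_{x,r}$ on $\R^{n-1}$ with
\begin{equation}\label{eq:plane}
|\nabla\ell_{x,r}|\le2\eta,\qquad|y_n-\ell_{x,r}(\pi y)|\le\delta r\quad\text{for }y\in E(10^3r)\cap B(x,10^3r).
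\end{equation}
For $r=1$ we take $\ell_{x,1}=0$. For $r<1$ we use Lemma \ref{lem:flat}. The slope bound holds because $|y_n-x_n|\le2\eta^2r$ on $E(2r)\cap\overline B(x,2r)$, while the convex hull of the projection of this set contains $B(\pi x,2\eta r)$. The same set shows that the planes are coherent: if $x'\in S(r')$, $r\le r'\le4r$ and $|\pi x-\pi x'|\le100r$, then
\begin{equation}\label{eq:coherent}
|\ell_{x,r}-\ell_{x',r'}|+r|\nabla\ell_{x,r}-\nabla\ell_{x',r'}|\le\delta r\quad\text{on }B(\pi x,100r).
\end{equation}

For $p\in\R^{n-1}$ define the $1$-Lipschitz function
\[
\rho(p)=\inf\{|p-\pi x|+r:\ r\le1\text{ dyadic},\ x\in S(r)\}.
\]
If $\rho(p)<r\le1$ and $r$ is dyadic, there is $x\in S(r)$ with $|p-\pi x|<r$.

\begin{lemma}\label{lem:graph}
There is a $C\eta$-Lipschitz function $f$ on $\R^{n-1}$ such that, with $X(p)=(p,f(p))$,
\begin{gather}
|f-\ell_{x,r}|\le\delta r\quad\text{on }B(\pi x,10r),\qquad x\in S(r),\label{eq:graph}\\
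\nu(X(p),r)\ge1-\epsilon-C\rho(p)/r,\qquad0<r\le1.\label{eq:ongraph}
\end{gather}
\end{lemma}

\begin{proof}
Take a Whitney partition of unity $\varphi_i$ on $\{\rho>0\}$ subordinate to balls $B(p_i,\rho(p_i)/10)$. If $\rho(p_i)\ge1/2$, let $\ell_i=0$. Otherwise let $\ell_i=\ell_{x_i,r_i}$, where $\rho(p_i)<r_i\le2\rho(p_i)$, $x_i\in S(r_i)$ and $|p_i-\pi x_i|<r_i$. Put $f=\sum\varphi_i\ell_i$ on $\{\rho>0\}$. If $\rho(p)=0$, the points $x\in S(r)$ with $|p-\pi x|<r$ converge as $r\to0$, by \eqref{eq:cone}, and we let $X(p)$ be their limit.

On $\{\rho=0\}$, \eqref{eq:graph} follows from \eqref{eq:plane}. Elsewhere it follows by summing \eqref{eq:coherent} over the dyadic scales between $r_i$ and $r$, since $r_i\le25r$ for the relevant $i$. By \eqref{eq:coherent} we also have $|\nabla f|\le2\eta+\delta$ on $\{\rho>0\}$. Together with \eqref{eq:graph} at the zeros of $\rho$, this gives the Lipschitz bound. Finally, \eqref{eq:ongraph} is trivial if $\rho(p)\ge r/10$. Otherwise it follows from \eqref{eq:near}, because $X(p)$ is within $2r'$ of $S(r')$ for every dyadic $r'\in(\rho(p),1]$.
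\end{proof}

\subsection{Exposed and tilted points}

At the points of $R$ the frequency need not have dropped. We show that there are few of them.

\begin{proposition}\label{prop:stop}
The set $R$ can be covered by balls centred in $B$ whose radii satisfy $\sum r_i^{n-1}\le C\eta$.
\end{proposition}

\begin{proof}
\textbf{Step 1 - Exposed points.}
For each $r$, choose a maximal $r/4$-separated family among the points of $S(r)$ that are exposed at scale $r$. Let $x$ belong to this family, and let $Y$ be the set of such exposed points in $\overline B(x,r/4)$. Every point of $\pi Y$ is within $\eta r$ of the boundary of the convex hull of $\pi Y$. By \eqref{eq:plane}, $Y$ is therefore covered by $C\eta^{2-n}$ balls of radius $\eta r$. These contribute $C\eta r^{n-1}$ to the sum.

Let $\xi$ be the direction in which $x$ is exposed. By \eqref{eq:cone}, no point of $S(r)$ projects into $B(\pi x+r\xi/4,r/8)$. Hence $r/16\le\rho\le2r$ on the disc $B(\pi x+r\xi/4,r/16)$. By this and \eqref{eq:cone}, the discs obtained from all $x$ and all $r$ have bounded overlap. They lie in a bounded set, so $\sum r^{n-1}\le C$.

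It remains to cover the tilted points. By Lemma \ref{lem:flat} there are none if $N<N_1$, so we assume $N\ge N_1$.

\textbf{Step 2 - Linear growth away from the graph.}
Fix a coordinate vector $\mathbf e$ of $\R^{n-1}$ and write
\[
\Delta_hf(p)=f(p+h\mathbf e)-2f(p)+f(p-h\mathbf e),\qquad\theta(p,h)=|\Delta_hf(p)|/h.
\]
By \eqref{eq:graph}, $\theta(p,h)\le\delta_0$ whenever $h\le1/2$ is dyadic and $\rho(p)\le3h$. Here $\delta_0$ is a quantity of type $\delta$, which we now keep fixed. Call $(p,r)$ \textit{deep} if $r\le1/16$ is dyadic and $\rho(p)\le10\delta_0r$. For a deep pair put
\[
\beta_\pm=N\nu\big(X(p),(16K_0)^{\pm1}r\big),\quad d=\frac{\beta_+-\beta_-+1}N,\quad\cD_r(p)=\frac1N\int_{\beta_-}^{\beta_+}\frac{d\beta}{\sqrt{\dist(\beta,\Z)}}.
\]
For other pairs put $\cD_r(p)=0$. For fixed $p$, the intervals $(\beta_-,\beta_+)$ have bounded overlap, and by \eqref{eq:ongraph} they lie in $[(1-\delta)N,N]$. So $d\le\delta$, and \eqref{eq:sqrtW} gives
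\begin{equation}\label{eq:total}
\sum_r\int\cD_r(p)\,dp\le\delta.
\end{equation}

Let $(p,r)$ be deep, $X=X(p)$ and $r'\in\{r,4r,16r\}$. We claim that
\begin{equation}\label{eq:V}
G(X+zr'\mathbf e_n,r')-G(X,r')\ge|z|/2\qquad\text{for }Cd\le|z|\le\eta^4.
\end{equation}
Take a dyadic $r_*\in[\eta^2r/2,\eta^2r]$. There is a point $x\in E(r_*)$ within $\delta r$ of $X$ that is neither exposed nor tilted at scale $r_*$. For each horizontal unit vector $\xi$, we can thus find $x'\in E(r_*)\cap\overline B(x,r_*)$ with $\xi\cdot(x'-x)>\eta r_*$ and $|x_n'-x_n|\le\eta^2r_*$. For $|y-X|\le2\eta^4r'$ and $s\in[r'/3,3r']$, the relations \eqref{eq:convex}, \eqref{eq:near} and \eqref{eq:equal} give
\[
\nabla G(y,s)\cdot(x'-x)\le G(y+x'-x,s)-G(y,s)+C\eta^4\le C\eta^4+\delta.
\]
The horizontal part of $\nabla G(y,s)$ is therefore at most $C\eta/r$. Now \eqref{eq:V} follows from Lemma \ref{lem:open} with $\lambda=1/2$ and $\omega=\pm\mathbf e_n$.

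\textbf{Step 3 - A three point inequality.}
Define
\[
g_r^\pm(p)=\min_{|z|\le\eta^4}\big(G(X(p)+zr\mathbf e_n,r)+z^2\mp z/4\big),\qquad g_r=g_r^+.
\]
These functions are $C/r$-Lipschitz in $p$. Let $(p,r)$ be deep. We claim that the six numbers
\[
g_{r'}^\pm(p)-G(X,r'),\qquad r'=r,4r,16r,
\]
differ from each other by at most $C\cD_r(p)$. By \eqref{eq:V}, the minima are attained where $|z|\le Cd$, and the six numbers are $O(d)$. If $\beta_+-\beta_-\ge1$, then $d\le2\cD_r(p)$ and we are done. Otherwise only $|z|\le C/N$ matters. With $\tau=r'^2/(2N)$ we have
\[
G(X+zr'\mathbf e_n,r')-G(X,r')=\frac1{2N}\Phi_{X,\tau}(\sqrt{2N}z\,\mathbf e_n).
\]
By Proposition \ref{prop:freq}(d), this expression is independent of $r'\in[r,16r]$ and even in $z$, up to an error $CN^{-1}\int\sqrt W\,d\sigma$. For the parity we use a scale at which $\sqrt W$ is at most its mean. By \eqref{eq:sqrtW} the error is at most $C\cD_r(p)$, which proves the claim. In particular,
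\begin{equation}\label{eq:scale}
|g_r(p)-2g_{4r}(p)+g_{16r}(p)|\le C\cD_r(p).
\end{equation}

Next let $h\le\delta_0r$, and suppose that $(p+ih\mathbf e,r)$ is deep for $|i|\le1$. We show that, for $r'=r,4r,16r$,
\begin{equation}\label{eq:three}
\frac{|\Delta_hf(p)|}{8r'}\le\Delta_hg_{r'}(p)+C\frac{h^2}{r^2}+C\sum_{|i|\le1}\cD_r(p+ih\mathbf e).
\end{equation}
Put $w=\Delta_hf(p)/(2r')$, and let $\pm$ be the sign of $w$. Let $z_1,z_2$ be minimizers for $g_{r'}^\pm$ at $p+h\mathbf e$ and $p-h\mathbf e$, and let $\bar z$ be their mean. All of $w,z_1,z_2$ are at most $\delta$ in size. The midpoint of the two minimizing points in $\R^n$ is $y=X(p)+(w+\bar z)r'\mathbf e_n$. By \eqref{eq:convex} and the identity $\bar z^2+\frac14(z_1-z_2)^2=\frac12(z_1^2+z_2^2)$,
\[
G(y,r')+\bar z^2\mp\bar z/4\le\tfrac12\big(g_{r'}^\pm(p+h\mathbf e)+g_{r'}^\pm(p-h\mathbf e)\big)+Ch^2/r^2.
\]
Testing the minimum at $p$ with $z=w+\bar z$ gives
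\[
|w|/4-|w|\,|w+2\bar z|\le\tfrac12\Delta_hg_{r'}^\pm(p)+Ch^2/r^2.
\]
Since $|g_{r'}^+-g_{r'}^-|\le C\cD_r$, this implies \eqref{eq:three}.

\textbf{Step 4 - The square function.}
Let $h$ and $\mu$ be dyadic, with $\rho(p)\le3h$ and $h^{1/3}\le\mu\le\delta_0$. Put $r=h/\mu\le\mu^2$. The pairs $(p+ih\mathbf e,r)$ with $|i|\le4$ are deep. Write $\overline\cD_r=\sum_{|i|\le4}\cD_r(p+i\mu r\mathbf e)$.

The inequality \eqref{eq:three} bounds the second differences of $g_{4r}$ and $g_{16r}$ from below. Moreover $\Delta_{4h}g(p)=\sum_{|i|\le3}(4-|i|)\Delta_hg(p+ih\mathbf e)$ for any function $g$. Combining these facts with \eqref{eq:scale}, we get
\[
\Delta_hg_r(p)\le2\Delta_hg_{4r}(p)+C(\mu^2+\overline\cD_r)\le\tfrac12\Delta_{4h}g_{4r}(p)+C(\mu^2+\overline\cD_r).
\]
We repeat this with $(4^kh,4^kr)$ in place of $(h,r)$ as long as $4^kr\le1/16$. By the Lipschitz bound, the term left at the end is at most $C\sqrt r\,\mu\le C\mu^2$. Using \eqref{eq:three} once more,
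\[
\mu\,\theta(p,h)\le C_2\mu^2+C\sum_{k\ge0}2^{-k}\,\overline\cD_{4^kr}.
\]

If $\theta(p,h)>8C_2h^{1/3}$, we can choose $\mu$ with $2C_2\mu<\theta(p,h)\le4C_2\mu$. Then $\cD_{4^kr}(p+i4^kh\mathbf e)\ge c(3/2)^k\mu^2$ for some $k\ge0$ and $|i|\le4$. Consequently, with all sums in $h,r,\mu$ over dyadic values,
\begin{equation}\label{eq:square}
\begin{split}
\sum_{h\le1/2}\int_{\{\rho\le3h\}}\theta(p,h)^2dp&\le C\sum_{h\le1/2}\min(\delta_0,h^{1/3})^2+C\sum_{k,r,\mu}\mu^2\big|\{\cD_r\ge c(3/2)^k\mu^2\}\big|\\
&\le\delta+C\sum_k(2/3)^k\sum_r\int\cD_r\,dp\le\delta.
\end{split}
\end{equation}
The last inequality is \eqref{eq:total}.

\textbf{Step 5 - Tilted points.}
Let $x\in S(r)$ be tilted at scale $r$. By \eqref{eq:plane}, $|\partial_{\mathbf e}\ell_{x,r}|\ge\eta^2/(2n)$ for some coordinate vector $\mathbf e$. On each line parallel to $\mathbf e$, take a translate of the dyadic grid. Let $m_h(p)$ be the slope of $f$ across the grid interval of length $h$ that contains $p$. By \eqref{eq:graph},
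\[
|m_r(p)-m_1(p)|\ge\eta^2/(4n)\qquad\text{for }p\in B(\pi x,r).
\]

The functions $m_h$ form a martingale. On an interval of length $2h$ with midpoint $p_0$, its increment is $\pm\theta(p_0,h)/2$. Discard the increments for which $\rho(p_0)>3h$. The result is still a martingale, and $m_r-m_1$ is unchanged on $B(\pi x,r)$, because $\rho\le2r$ there. We apply Doob's maximal inequality, average over the translates of the grid, integrate over the lines, and sum over $\mathbf e$. By \eqref{eq:square}, the union of all the discs $B(\pi x,r)$ has measure at most $C\eta^{-4}\delta\le\eta$.

Select disjoint discs $B(\pi x_i,r_i)$ greedily, in order of decreasing radius. By \eqref{eq:cone}, the balls $B(x_i,5r_i)$ cover the tilted points in question, and $\sum r_i^{n-1}\le C\eta$.
\end{proof}

For small $\eta$, the balls in Proposition \ref{prop:stop} are $N$-admissible. We fix $\eta$ so small that
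\begin{equation}\label{eq:R}
2^{n-1}\cH(Z\cap R)\le\tfrac12\cF(N),
\end{equation}
and then we fix $N_1$ and $\epsilon$.

\subsection{Good cubes and the recursion}\label{sub:rec}

From now on, constants may depend on $\eta$, $N_1$ and $\epsilon$. To a dyadic cube $I\subset\R^{n-1}$ of side $r=r_I$ we attach the cell
\[
U(I)=\{x\in B\setminus R:\ \pi x\in I,\ r\le|x_n-f(\pi x)|+\rho(\pi x)<2r\}.
\]
The cells cover $B\setminus R$, except for a part of the graph of $f$, which has measure at most $C$. We only consider cubes with a nonempty cell. They satisfy $r\le4$, and $\rho\le Cr$ on the concentric cube $200I$.

Let $0<\lambda\le1$ and $\kappa+\lambda\le1$. If $\nu(x,\lambda r)\le\kappa$, then by \eqref{eq:near} the ball $\overline B(x,\lambda^2r/(12K))$ is $(\kappa+\lambda)N$-admissible, or else $(\kappa+\lambda)N<1$ and the ball contains no zeros. Therefore
\begin{equation}\label{eq:cell}
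\nu(\cdot,\lambda r)\le\kappa\text{ on }U(I)\quad\Longrightarrow\quad\cH(Z\cap U(I))\le C\lambda^{-2}\cF((\kappa+\lambda)N)\,r^{n-1}.
\end{equation}
We estimate the cells in three ways.

\textbf{All cubes.}
By \eqref{eq:plane} and \eqref{eq:graph}, a point of $U(I)$ is not in $S(r/4)$. As it is not in $R$, it is not in $E(r/4)$. So \eqref{eq:cell} with $\lambda=\epsilon/4$ gives
\begin{equation}\label{eq:all}
\cH(Z\cap U(I))\le C\cF((1-\epsilon/2)N)\,r^{n-1}.
\end{equation}

\textbf{Good cubes.}
Let $\lambda\le\lambda_0$ be dyadic, where $\lambda_0$ is a small dyadic constant. Call $p$ \textit{calm} at scale $r$ if
\[
\rho(p)\le\lambda r,\qquad r\le\lambda,\qquad\nu(X(p),r/\lambda)-\nu(X(p),\lambda r)\le\lambda.
\]
Call $I$ \textit{$\lambda$-good} if every point of $100I$ is within $\lambda r$ of a point that is calm at scale $r$. Since $\nu$ is monotone with values in $[0,1]$, each $p$ fails to be calm for at most $C\lambda^{-2}$ dyadic scales $r\in[\rho(p)/C,4]$. If $I$ is not $\lambda$-good, then $200I$ contains a disc of radius $\lambda r$ with no calm point. By Fubini's theorem,
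\begin{equation}\label{eq:pack}
\sum_{I\text{ not $\lambda$-good}}r_I^{n-1}\le C\lambda^{-n-1}.
\end{equation}

Suppose that $I$ is $\lambda$-good and $\lambda\ge1/N$. By \eqref{eq:near} and \eqref{eq:ongraph}, there is $\nu_0\in[1/2,1]$ such that $|\nu(X(p),\cdot)-\nu_0|\le C\lambda$ on $[\lambda r,r/\lambda]$ for all calm $p\in200I$. If $G$ and $\nu$ are formed with $\nu_0N$ in place of $N$, these points $X(p)$ are $C\lambda$-pinched at all scales comparable to $r$. By Lemma \ref{lem:simplex}, the graph over $100I$ is within $C\lambda^{1/4}r$ of a hyperplane $\Pi$, which must have slope at most $C\eta$.

Since $\rho\le2\lambda r$ on $I$, each $x\in U(I)$ satisfies $r/4\le\dist(x,\Pi)\le3r$. We apply Lemma \ref{lem:hyperplane}, with $\lambda^{1/5}$ in place of $\epsilon$, at the projection of $x$ onto $\Pi$ and at scale $\dist(x,\Pi)$. It gives $\nu(x,\lambda r)\le C\lambda^{\gamma/5}$. By \eqref{eq:cell},
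\begin{equation}\label{eq:good}
\cH(Z\cap U(I))\le C\lambda^{-2}\cF(\lambda^{\gamma/6}N)\,r^{n-1}.
\end{equation}

\textbf{Rigid cubes.}
Let $\delta_N$ be as in Lemma \ref{lem:rigid}, for a small dimensional $a$, and let $\tau=(10nr)^2$. Call $p$ \textit{still} at scale $r$ if
\[
\rho(p)\le r/100,\qquad r\le1/N,\qquad\beta(X(p),\tau)-\beta(X(p),e^{-3}\tau)\le\delta_N.
\]
Call $I$ \textit{rigid} if each of its points is within $r/(100n)$ of a point that is still at scale $r$. In that case, choose still points near one vertex of $I$ and near the $n-1$ adjacent vertices. The hyperplane through the corresponding points of the graph has slope at most $C\eta$, and its distance from $U(I)$ is at least $r/2$. Lemma \ref{lem:rigid} gives $Z\cap U(I)=\emptyset$.

By Proposition \ref{prop:freq}(a), the set of $\sigma$ where $\beta(X(p),\cdot)\le N$ and $\dist(\beta,\Z)\ge\delta_N/3$ consists of at most $N+1$ intervals, each of length at most $C\log(1/\delta_N)$. So each $p$ fails to be still for at most $CN^3$ dyadic scales $r\in[\rho(p)/C,4]$. As before,
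\begin{equation}\label{eq:packrigid}
\sum_{I\text{ not rigid}}r_I^{n-1}\le CN^3.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We sum over the cubes that are not rigid. If $N<1/\lambda_0$, we use \eqref{eq:all} and \eqref{eq:packrigid}. Otherwise we use \eqref{eq:all} and \eqref{eq:pack} for the cubes that are not $\lambda_0$-good. We group the remaining cubes by the smallest dyadic $\lambda\in[1/N,\lambda_0]$ for which they are $\lambda$-good. Each group has $\sum r_I^{n-1}\le C\lambda^{-n-1}$, by \eqref{eq:pack} if $\lambda\ge2/N$ and by \eqref{eq:packrigid} if $\lambda<2/N$. To these cubes we apply \eqref{eq:good}.

If $E(1)=\emptyset$, the argument for \eqref{eq:all} applies directly to $B$ and gives $\cH(Z\cap B)\le C\cF((1-\epsilon/2)N)$. We now add \eqref{eq:R}, take the supremum over $B$, and absorb $\frac12\cF(N)$. The result is
\[
\cF(N)\le C_3+C_3\,\cF((1-\epsilon/2)N)+C_3\sum_{\lambda\le\lambda_0\text{ dyadic}}\lambda^{-n-3}\cF(\lambda^{\gamma/6}N)
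\]
for $1\le N\le N_*$, where $C_3$ is dimensional. Choose $\alpha=\alpha(n)$ so large that
\[
C_3(1-\epsilon/2)^\alpha+C_3\sum_{\lambda\le\lambda_0\text{ dyadic}}\lambda^{\alpha\gamma/6-n-3}\le\frac12.
\]
The finite number $s=\sup_{1\le N\le N_*}N^{-\alpha}\cF(N)$ then satisfies $s\le C_3+s/2$. Hence $\cF(N)\le2C_3N^\alpha$. Letting the mesh tend to zero proves \eqref{eq:goal}, and the theorem follows with a larger $\alpha$.
\end{proof}

\section{Application to heat flows}\label{sec:app}

To prove Theorem \ref{thm:flow}, we only need to bound the doubling index at time $1$ in local coordinates. Constants may now depend on $(M,g_t)$, $\|b\|_\infty$ and $\|V\|_\infty$.

\subsection{Control of the growth}

Let $u$ solve \eqref{eq:flow} with $\|u_0\|_2=1$. Take norms with respect to $g_t$, and put $q(t)=\|\nabla u\|_2^2/\|u\|_2^2$ and $h=b\cdot\nabla u+Vu$. As long as $u(\cdot,t)\not\equiv0$, we have $\|h\|_2^2\le C(1+q)\|u\|_2^2$ and
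\[
q'\le\frac{-2\|\Delta u+qu\|_2^2-2\langle\Delta u+qu,h\rangle}{\|u\|_2^2}+Cq\le C(1+q).
\]
Hence $q\le C\lambda$. The energy identity gives $-C(1+q)\le(\log\|u\|_2^2)'\le C$. Therefore $\|u(\cdot,t)\|_2\le C$ on $[0,1]$, and $\|u(\cdot,1)\|_2\ge e^{-C\lambda}$.

\subsection{The nodal bound}

Cover $M$ by finitely many small coordinate balls. In each chart, \eqref{eq:flow} has the form \eqref{eq:main}. On one of the balls, the $L^2$ norm of $u(\cdot,1)$ is at least $e^{-C\lambda}$. Since $M$ is connected, a bounded number of applications of \eqref{eq:EFV} gives the same on every ball. After a fixed rescaling we thus have $N_u\le C\lambda$ in every chart, and Theorem \ref{thm:main} gives the first assertion of Theorem \ref{thm:flow}.

Finally, let $\phi=\sum_{\lambda_j\le\lambda}a_j\phi_j\ne0$, where $-\Delta_g\phi_j=\lambda_j\phi_j$. Then
\[
u=\sum_{\lambda_j\le\lambda}a_je^{\lambda_j(1-t)}\phi_j
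\]
solves the heat equation, $u(\cdot,1)=\phi$, and $\|\nabla u_0\|_2^2\le\lambda\|u_0\|_2^2$. This proves the second assertion. \qed

\begin{thebibliography}{HKM}

\bibitem[An]{An} S. Angenent, \textit{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988).

\bibitem[BBH]{BBH} T. Beck, S. Becker-Kahn and B. Hanin, \textit{Nodal sets of smooth functions with finite vanishing order and $p$-sweepouts}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem[CKL]{CKL} G. Camliyurt, I. Kukavica and L. Li, \textit{Upper bounds of nodal sets for Gevrey regular parabolic equations}.

\bibitem[DS]{DS} G. David and S. Semmes, \textit{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque 193 (1991).

\bibitem[DF]{DF} H. Donnelly and C. Fefferman, \textit{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988).

\bibitem[EFV]{EFV} L. Escauriaza, F. J. Fern\'andez and S. Vessella, \textit{Doubling properties of caloric functions}, Appl. Anal. 85 (2006); arXiv:math/0611462.

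\bibitem[GR]{GR} B. Georgiev and G. Roy-Fortin, \textit{Polynomial upper bound on interior Steklov nodal sets}, J. Spectr. Theory 9 (2019).

\bibitem[HKM]{HKM} M. Hallgren, R. Koirala and Z. Ma, \textit{Structure theory of parabolic nodal and singular sets}, arXiv:2511.11570.

\bibitem[Ha]{Ha} R. Hamilton, \textit{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. 1 (1993).

\bibitem[HL]{HL} Q. Han and F.-H. Lin, \textit{Nodal sets of solutions of parabolic equations II}, Comm. Pure Appl. Math. 47 (1994).

\bibitem[HJ]{HJ} Y. Huang and W. Jiang, \textit{The nodal sets of solutions to parabolic equations}, arXiv:2406.05877.

\bibitem[JL]{JL} D. Jerison and G. Lebeau, \textit{Nodal sets of sums of eigenfunctions}, in Harmonic Analysis and Partial Differential Equations, Univ. Chicago Press, 1999.

\bibitem[J]{J} P. Jones, \textit{Rectifiable sets and the traveling salesman problem}, Invent. Math. 102 (1990).

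\bibitem[K]{K} I. Kukavica, \textit{Hausdorff measure of level sets for solutions of parabolic equations}, Internat. Math. Res. Notices (1995).

\bibitem[Li]{Li} F.-H. Lin, \textit{Nodal sets of solutions of elliptic and parabolic equations}, Comm. Pure Appl. Math. 44 (1991).

\bibitem[Lo]{Lo} A. Logunov, \textit{Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure}, Ann. of Math. 187 (2018).

\bibitem[NV]{NV} A. Naber and D. Valtorta, \textit{Volume estimates on the critical sets of solutions to elliptic PDEs}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[O]{O} OpenAI, \textit{Power-law violations of Yau's nodal upper bound}, preprint, September 2026, github.com/openai/math.

\bibitem[P]{P} C.-C. Poon, \textit{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996).

\end{thebibliography}

\end{document}
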